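\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bb}{\mathbf b}
\newcommand{\bg}{\mathbf g}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The critical function near a resonance]{The critical function of the standard map near a resonance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}{\sc Abstract}\end{center}
\begin{quote}
{\footnotesize We determine the asymptotic size of the breakdown threshold of the invariant circles of the standard map near every rational rotation number. This proves the scaling law conjectured by Carletti and Laskar, with an explicit constant. It also disproves the conjecture that the threshold is comparable to $e^{-\beta B}$ for some $\beta$, where $B$ is the Brjuno function.}
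\end{quote}

\begin{center}{\sc Keywords}\end{center}
\begin{quote}
{\footnotesize Standard map, Critical function, Brjuno function, Splitting of separatrices.}
\end{quote}

\section{Introduction}

For $\eps\ge0$, the standard map is
$$
F(x,y)=(x+y-\eps\sin x,\ y-\eps\sin x).
$$
It commutes with $S(x,y)=(x+2\pi,y)$, and so acts on a cylinder. Its orbits satisfy $y_n=x_n-x_{n-1}$ and
\begin{equation}\label{orbit}
x_{n+1}-2x_n+x_{n-1}=-\eps\sin x_n .
\end{equation}
An \emph{invariant circle} is a non-contractible invariant simple closed curve. By a theorem of Birkhoff it is a Lipschitz graph, and it has a rotation number $\omega=\lim x_n/2\pi n$. We call it a \emph{KAM circle} if it is parametrized by a real analytic embedding $\gamma$ with $S\gamma(t)=\gamma(t+1)$ and $F\gamma(t)=\gamma(t+\omega)$. The \emph{critical function} $\eps_c(\omega)$ is the supremum of the numbers $\eps'$ such that a KAM circle of rotation number $\omega$ exists for every $\eps\in[0,\eps']$.

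The Brjuno function is
\begin{equation}\label{brjuno}
B(\omega)=\sum_{k\ge0}\omega^{(0)}\cdots\omega^{(k-1)}\log\bigl(1/\omega^{(k)}\bigr),
\end{equation}
where $\omega^{(0)}$ and $\omega^{(k+1)}$ are the fractional parts of $\omega$ and $1/\omega^{(k)}$. By work of Davie \cite{D} and of Berretti and Gentile \cite{BG1}, the expansion of the KAM circle in powers of $\eps$ has a radius of convergence comparable to $e^{-2B(\omega)}$. This is only a lower bound for $\eps_c(\omega)$. Two conjectures have been made about $\eps_c$ itself.

The first goes back to Marmi and Stark \cite{MS}. As formulated in \cite[\S1]{BG2}, it says that
\begin{equation}\label{conjMS}
\sup_{B(\omega)<\infty}\bigl|\log\eps_c(\omega)+\beta B(\omega)\bigr|<\infty
\end{equation}
for some $\beta$, expected to be $1$. The second, due to Carletti and Laskar \cite{CL}, says that for every irreducible fraction $p/q$ there is $c_{p/q}>0$ such that
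\begin{equation}\label{conjCL}
\eps_c(\omega)\sim c_{p/q}\,|\omega-p/q|^{1/q}\qquad(\omega\to p/q).
\end{equation}
Since $\eps_c$ vanishes on a dense set, the limit must be taken along arithmetically well-behaved sequences, as stressed in \cite{BG2}.

For $q=1$, Carletti and Laskar proved that the interval of missing rotation numbers around the resonance has length of order $\eps$. They used Gelfreich's proof \cite{G} of Lazutkin's splitting formula and a theorem of Treschev and Zubelevich \cite{TZ}, whose hypotheses fail for the standard map when $q\ge2$. For $q\ge2$, the evidence in \cite{CL,BG2} is numerical.

\medskip

We prove \eqref{conjCL} and disprove \eqref{conjMS}. Fix $p/q$. Define positive numbers $g_1,\dots,g_q$ and $b_1,\dots,b_{q-1}$ recursively by
\begin{equation}\label{defg}
\sum_{k=1}^q g_kz^k\equiv z\exp\sum_{k=1}^{q-1}b_kz^k \pmod{z^{q+1}},\qquad b_k=\frac{g_k}{4\sin^2(\pi kp/q)},
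\end{equation}
and put
$$
\rho=\rho(p/q)=2^{1-q}q^3g_q .
$$
For example, $\rho(0)=\rho(1/2)=1$, $\rho(1/3)=9/8$ and $\rho(1/4)=5/3$. Choose integers $p',q'$ with $p'q-pq'=1$, and set
\begin{equation}\label{defA}
A=A(\omega)=\frac{p'-q'\omega}{q\omega-p}=\frac1{q(q\omega-p)}-\frac{q'}q .
\end{equation}
We say that $\omega$ tends to $p/q$ \emph{regularly} if there is a fixed $N$ such that $\operatorname{dist}(kA,\Z)\ge1/(Nk^N)$ for all $k\ge1$. If $p/q=[a_0;a_1,\dots,a_m]$, this holds for the noble numbers
\begin{equation}\label{noble}
\omega_n=[a_0;a_1,\dots,a_m,n,1,1,1,\dots],
\end{equation}
and more generally when the partial quotients after $n$ are uniformly bounded.

\begin{theo}\label{th1}
Let $p/q$ be irreducible.

$(i)$ As $\omega\to p/q$,
$$
\eps_c(\omega)^q\le\bigl(1+o(1)\bigr)\,\frac{\pi^2q^2}{\rho(p/q)}\,\Bigl|\omega-\frac pq\Bigr| .
$$

$(ii)$ If $\omega\to p/q$ regularly, equality holds in $(i)$.

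$(iii)$ Let $\omega^+(\eps)$ be the infimum of the rotation numbers $>p/q$ of invariant circles, and $\omega^-(\eps)$ the supremum of those $<p/q$. Then
$$
\omega^\pm(\eps)-\frac pq\sim\pm\frac{\rho(p/q)}{\pi^2q^2}\,\eps^q\qquad(\eps\to0).
$$
\end{theo}

The circles we construct are KAM circles, and those we exclude are arbitrary. The theorem therefore holds whatever regularity is required of the circles in the definitions of $\eps_c$ and $\omega^\pm$.

The exponent $1/q$ agrees with $\beta=1$. The constants, however, are incompatible with \eqref{conjMS}.

\begin{theo}\label{th2}
For every real $\beta$, the function $\log\eps_c+\beta B$ is unbounded on the noble numbers of every non-empty open interval.
\end{theo}

Both results rest on a third. For small $\eps>0$, the map $F$ has a hyperbolic periodic orbit of rotation number $p/q$, with multipliers $e^{\pm h}$, where
$$
h^2\sim\rho\,\eps^q
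$$
(see \S\ref{pendulum}). Two of its points tend to $(-\pi/q,2\pi p/q)$ and $(\pi/q,2\pi p/q)$. Consider the unstable branch leaving the first towards the right, and the stable branch reaching the second from the left. Their first passages over $|x|\le\pi/2q$ are graphs. Let $d(\eps)$ be the largest vertical distance between these graphs.

\begin{theo}\label{th3}
For every $p/q$,
$$
d(\eps)=\exp\Bigl(-\frac{\pi^2+o(1)}h\Bigr)\qquad(\eps\to0).
$$
\end{theo}

For $q=1$ this is contained in \cite{G}; see \cite{BGM} for fixed points of more general maps. The upper bound is of the kind proved by Fontich and Sim\'o \cite{FS}. The main point is the lower bound at every resonance. It amounts to the non-vanishing of a Stokes constant for a system of $q$ coupled equations, which we deduce from the positivity of a Borel transform. For a single equation, sign arguments of this type are due to Suris \cite{Su} and to Gelfreich and Sauzin \cite{GS}. The use of the semi-standard map near the complex singularity is Lazutkin's idea. The comparison of the splitting with the distance from a circle to the separatrix goes back to Chirikov \cite{C}.

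In \S\ref{gen} we introduce coordinates adapted to the resonance. The upper bound of Theorem \ref{th3} is proved in \S\ref{upper}. The positivity argument occupies \S\ref{inner}, and gives the lower bound in \S\ref{lower}. In \S\ref{circles} we decide which circles exist near the resonance. Theorems \ref{th1} and \ref{th2} follow in \S\ref{proof1} and \S\ref{proof2}, and \S\ref{questions} lists some open questions.

Implied constants may depend on $p/q$, but not on $\eps$. A holomorphic map is called real if it commutes with complex conjugation.

\section{Generalities}\label{gen}

\subsection{Two commuting maps and the action}

Put
$$
G=S^{-p}F^q,\qquad J=S^{-p'}F^{q'},
$$
so that $S=G^{q'}J^{-q}$ and $F=G^{p'}J^{-p}$. The involution
$$
\mathcal I(x,y)=(-x,\,y-\eps\sin x)
$$
sends the orbit $(x_n)$ to $(-x_{-n})$. It conjugates $G$ to $G^{-1}$.

We have $F^*(y\,dx)-y\,dx=dW_F$, where $W_F=\frac12(y-\eps\sin x)^2+\eps\cos x$ is $S$-invariant. Hence $F$ and $S$ lift to commuting maps
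$$
(P,s)\mapsto(FP,s+W_F(P)),\qquad (P,s)\mapsto(SP,s)
$$
of $\R^2\times\R$ which preserve $ds-y\,dx$. Let $(GP,s+W_G(P))$ be the resulting lift of $G$. A \emph{fundamental arc} is a real arc $\gamma$ from a point $P$ to $GP$. Its \emph{action} is $\int_\gamma y\,dx-W_G(P)$. We shall use two properties.

\smallskip
$\bullet$ Since the lifts commute, the action is unchanged when $G$ or $J$ is applied to $\gamma$.

\smallskip
$\bullet$ Let $c$ be a path joining the initial points of two fundamental arcs $\gamma,\gamma'$. The difference of their actions is the integral of $y\,dx$ around the loop formed by $\gamma$, $Gc$, $\gamma'$ and $c$. It is thus the signed area between the two arcs.

\subsection{Resonant coordinates}\label{coord}

Let $\alpha=2\pi p/q$. For complex $\theta$, put
$$
z_\pm=\tfrac12\eps e^{\pm i\theta},\qquad \zeta=|z_+|+|z_-|,\qquad\text{and}\qquad \mu=\sqrt{\rho\eps^q}.
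$$
For small complex $\nu$ we choose $u(\theta)=u(\theta,\nu)$, odd in $\theta$, as a combination of the monomials $z_+^jz_-^k$ with $j+k\le q$ and $q\nmid j-k$. We require that
$$
\mathcal E=u(\theta+\alpha+\nu)-2u(\theta)+u(\theta-\alpha-\nu)+\eps\sin(\theta+u(\theta))
$$
contain none of these monomials. The divisors $4\sin^2((j-k)(\alpha+\nu)/2)$ do not vanish, so this determines $u$ degree by degree. By oddness, $\mathcal E$ has no term with $j=k$. For $\nu=0$ and $z_-=0$, the recursion for $iu$ is \eqref{defg}. Therefore
$$
\mathcal E=q^{-3}\mu^2\sin q\theta+O\bigl(\zeta^q(\zeta+|\nu|)\bigr).
$$

Define $(x,y)=\Phi(\theta,\nu)$ by
$$
x=\theta+u(\theta),\qquad y=\alpha+\nu+u(\theta)-u(\theta-\alpha-\nu).
$$
Since $D\Phi=\mathrm{id}+O(\zeta)$, this is a real holomorphic chart on the convex set where $\zeta$ and $|\nu|$ are below a small constant. By construction,
\begin{align*}
F\Phi(\theta,\nu)&=\Phi(\theta+\alpha+\nu,\nu)-(\mathcal E,\mathcal E),\\
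\mathcal I\Phi(\theta,\nu)&=\Phi(-\theta,\nu)-(0,\mathcal E).
\end{align*}
In the coordinates $X=q\theta$, $Y=q^2\nu$, the map $G$ is thus given by
\begin{equation}\label{G}
\begin{aligned}
X'&=X+Y+O(\zeta^q),\\
Y'&=Y-\mu^2\sin X+O\bigl(\zeta^q(\zeta+|Y|)\bigr).
\end{aligned}
\end{equation}
The same holds for $G^{-1}$ with the signs of the increments reversed. Moreover
\begin{equation}\label{JI}
\begin{aligned}
J(X,Y)&=\bigl(X-2\pi+O(|Y|+\zeta^q),\ Y+O(\zeta^q)\bigr),\\
\mathcal I(X,Y)&=(-X,Y)+O(\zeta^q).
\end{aligned}
\end{equation}

\subsection{The pendulum limit}\label{pendulum}

We call $(X,Y/\mu)$ the \emph{scaled coordinates}. In them, as $\eps\to0$, the field $(G-\mathrm{id})/\mu$ tends to the pendulum field $(Y,-\sin X)$, and $J$ tends to the translation by $(-2\pi,0)$. Both limits are locally uniform on $\C^2$. By the convergence of Euler's method, $G^{\lfloor t/\mu\rfloor}$ tends to the time-$t$ flow near every complex point whose trajectory exists on the real interval $[0,t]$.

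By the implicit function theorem, $G$ has a unique fixed point $Q$ near $(\pi,0)$. Its multipliers are $e^{\pm h}$ with $h\sim\mu$. The unique fixed point near $(-\pi,0)$ is $JQ=\mathcal IQ$.

The next lemma is a weak form of the uniform normal form of \cite{FS}.

\begin{lem}\label{local}
There are real holomorphic charts $K(\xi,\eta)$ centred at $Q$ and defined on a fixed bidisc, which converge in scaled coordinates to a chart $K_0$, and in which
$$
G(\xi,\eta)=\bigl(e^h\xi\,(1+O(h\xi\eta)),\ e^{-h}\eta\,(1+O(h\xi\eta))\bigr).
$$
\end{lem}

\begin{proof}
For $k\ge2$ the matrix $h(e^{kh}-DG(Q))^{-1}$ has norm $O(1/k)$, and the nonlinear part of $G$ is $O(h)$. Take an unstable eigenvector $P_1$ which has a non-zero limit. The equation $P(e^h\xi)=GP(\xi)$, with $P=Q+\sum_{k\ge1}P_k\xi^k$, is then solved by contraction in the norm $\sum|P_k|r^k$, with $r$ independent of $\eps$. Each $P_k$ converges as $\eps\to0$. Let $\tilde P$ be the analogous parametrization of the stable manifold.

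In the chart $P(\xi)+\tilde P(\eta)-Q$ we have $G=(e^h\xi a,e^{-h}\eta b)$. Here $a(\xi,0)=b(0,\eta)=1$, and $(a-1)/h$ and $(b-1)/h$ converge. Replace $\xi$ and $\eta$ by
$$
\xi\prod_{n\ge0}a(0,e^{-nh}\eta),\qquad \eta\prod_{n\ge1}b(e^{-nh}\xi,0)^{-1}.
$$
The logarithms of these products converge as Riemann sums. The new factors $a,b$ equal $1$ on both axes, which gives the result.
\end{proof}

The upper separatrix of the pendulum is
$$
P_0(w)=\bigl(4\arctan e^w-\pi,\ 2/\cosh w\bigr).
$$
Put
$$
P^u(w)=G^mJK(e^{w-mh},0),\qquad P^s(w)=G^{-m}K(0,e^{-w-mh})
$$
for any large $m$. These are real entire maps into the $(x,y)$-space, and they satisfy $P(w+h)=GP(w)$. After multiplying $\xi$ and $\eta$ by fixed real constants, we have
\begin{equation}\label{conv}
P^u\to P_0,\qquad P^s\to P_0
\end{equation}
in scaled coordinates. The convergence is locally uniform on the strip $|\Im w|<\pi$, cut along $\pm i\pi/2+[0,\infty)$ for $P^u$ and along $\pm i\pi/2+(-\infty,0]$ for $P^s$. By uniqueness of the linearization,
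\begin{equation}\label{rev}
\mathcal IP^u(-w)=P^s(w+\mathrm{const}).
\end{equation}

\section{Upper bound for the splitting}\label{upper}

The first coordinate of $P_0$ is injective on $|\Im w|<\pi/2$. Over any compact part of this strip, $P^s$ therefore describes a graph $Y=Y^s(X)$ when $\eps$ is small. Set
$$
\Delta(w)=Y-Y^s(X),\qquad\text{where }(X,Y)=P^u(w).
$$
The function $(Y-Y^s(X))\circ G$ vanishes on the graph. By \eqref{G} and Cauchy's inequality, its derivative in $Y$ is $1+O(\zeta^q+|dY^s/dX|)$. Hence
\begin{equation}\label{quasi}
\Delta(w+h)=\bigl(1+O(\zeta^q+\sup|dY^s/dX|)\bigr)\Delta(w),
\end{equation}
the supremum being taken near the image point. On compact parts of the strip the factor is $1+O(h)$. The maxima of $|\Delta|$ on any two fixed real intervals are thus comparable. Since $D\Phi$ is close to the identity,
$$
d(\eps)\asymp\max_{[-1,1]}|\Delta| .
$$

\begin{prop}\label{propupper}
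Uniformly for complex $|w|\le1$,
$$
|\Delta(w)|\le\exp\Bigl(-\frac{\pi^2-2\pi|\Im w|-o(1)}h\Bigr).
$$
\end{prop}

\begin{proof}
The fundamental arcs of $P^u(\R)$ all have the action of the constant arc at $JQ$. Those of $P^s(\R)$ have the action of the constant arc at $Q$, which is the same. The signed area between them is zero. So, unless $\Delta$ vanishes identically, it changes sign. By \eqref{quasi} it then has two real zeros $w_1,w_2$, distinct modulo $h$, and vanishes at their translates by $h\Z$.

Fix $\delta>0$ and a large $L$. The function
$$
\frac{\Delta(w)}{\sin(\pi(w-w_1)/h)\,\sin(\pi(w-w_2)/h)}
$$
is holomorphic near the rectangle $|\Re w|\le L$, $|\Im w|\le\pi/2-\delta$. It is $O(e^{-(\pi^2-2\pi\delta)/h})$ on the horizontal sides. It is $O(1)$ on the vertical sides, once these have been moved by $O(h)$ so as to stay at distance $h/4$ from $w_j+h\Z$. Seen from $|w|\le1$, the harmonic measure of the vertical sides tends to $0$ as $L\to\infty$. The two-constants theorem gives the result.
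\end{proof}

\section{The inner equation}\label{inner}

Let $\Sigma$ be the sector $\pi/3<\arg\tau<7\pi/6$, and $\Sigma^*$ its image under $\tau\mapsto-\bar\tau$. A statement holds \emph{on $\Sigma$} if it holds uniformly, for large $|\tau|$, in every closed subsector. A function is \emph{negligible} if it is $O(e^{-2\pi\Im\tau})$ as $\Im\tau\to+\infty$ in every vertical strip of finite width. Put
$$
\lambda=e^{i\alpha},\qquad z(\tau)=\Bigl(\frac2{q^3g_q}\Bigr)^{1/q}(\tau/i)^{-2/q},
$$
with the branch that is positive on $i\R_+$.

\begin{prop}\label{stokes}
Let $(\varphi_n)_{n\in\Z/q\Z}$ be holomorphic on $\Sigma$, with $\varphi_n=\log z+o(1)$ and
\begin{equation}\label{eqinner}
\varphi_{n+1}(\tau+1/q)-2\varphi_n(\tau)+\varphi_{n-1}(\tau-1/q)=-\lambda^ne^{\varphi_n(\tau)} .
\end{equation}
Put $\varphi^*_n(\tau)=\overline{\varphi_{-n}(-\bar\tau)}$. There is no $c\in\C$ for which all the differences $\varphi_n(\tau)-\varphi_n^*(\tau+c)$ are negligible.
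\end{prop}

\subsection{A truncated Borel transform}

Consider pairs $f=(f_1,f_2)$, holomorphic on $\Sigma$ and $\Sigma^*$ respectively, which are $O(|\tau|^{-a})$ for some $a>0$, and such that $f_1-f_2$ is negligible. They form an algebra. For $0<t<2\pi$, define
$$
2\pi\hat f(t)=\int_{L_1}f_1e^{-it\tau}d\tau+\int_{L_2}f_2e^{-it\tau}d\tau+\int_{iR}^{i\infty}(f_1-f_2)e^{-it\tau}d\tau .
$$
Here $R$ is large, $L_1$ is the half-line $iR+e^{9i\pi/8}\R_+$ and $L_2$ is the half-line $iR+e^{-i\pi/8}\R_+$, both oriented from left to right. By Cauchy's theorem the junction point $iR$ may be moved.

\begin{lem}\label{borel}
The function $\hat f$ is continuous on $(0,2\pi)$ and integrable at $0$. Moreover:

$(i)$ $\hat f(t)=O(1/(2\pi-t))$ as $t\to2\pi$;

$(ii)$ the transforms of $-if'$ and of $f(\cdot+c)$, $c\in\R$, are $t\hat f$ and $e^{ict}\hat f$;

$(iii)$ if $f_2(\tau)=\overline{f_1(-\bar\tau)}$, then $\hat f$ is real;

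$(iv)$ if $f_1,f_2\sim(\tau/i)^{-a}$, then $\hat f(t)\sim t^{a-1}/\Gamma(a)$ as $t\to0$;

$(v)$ $\widehat{fg}(t)=(\hat f*\hat g)(t)=\int_0^t\hat f(t')\hat g(t-t')\,dt'$.
\end{lem}

\begin{proof}
Continuity and $(i)$--$(iii)$ follow directly from the definition. For small $t$, take $R=1/t$ and use $t\tau$ as the variable. The third integral is then exponentially small. This gives $\hat f=O(t^{a-1})$, and $(iv)$ follows from Hankel's formula.

Let $0<\kappa<2\pi$ and $\tau_0=-1+is$. Multiply $\hat f$ by $e^{it\tau_0}$ and integrate over $(0,\kappa)$. This replaces $e^{-it\tau}$ by
$$
\frac{1-e^{i\kappa(\tau_0-\tau)}}{i(\tau-\tau_0)},
$$
and Cauchy's formula gives
$$
\int_0^\kappa\hat f(t)e^{it\tau_0}dt=f_1(\tau_0)+O(e^{-\kappa s})\qquad(s\to+\infty).
$$
Apply this to $f$, $g$ and $fg$. With $k(t)=e^{-it}(\widehat{fg}-\hat f*\hat g)(t)$, we find that $\int_0^\kappa k(t)e^{(\kappa-t)s}dt$ is bounded for $s>0$. This entire function of $s$ has exponential type and is bounded for $\Re s\le0$. By Phragm\'en--Lindel\"of it is constant. It tends to $0$ at $-\infty$, so $k=0$ on $(0,\kappa)$.
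\end{proof}

\subsection{Asymptotics of the harmonics}

Let $\varphi$ be as in Proposition \ref{stokes}. Write
$$
\varphi_n=\sum_{k=1}^q\bb_k\lambda^{nk},\qquad \lambda^ne^{\varphi_n}=\sum_{k=1}^q\bg_k\lambda^{nk}.
$$
Then $e^{\bb_q}\sim z$, and $\bb_k=o(1)$ for $k<q$. Equation \eqref{eqinner} becomes
\begin{equation}\label{harm}
2\bb_k(\tau)-\lambda^k\bb_k(\tau+1/q)-\lambda^{-k}\bb_k(\tau-1/q)=\bg_k(\tau).
\end{equation}

\begin{lem}\label{asympt}
For $1\le k\le q$ we have $\bg_k\sim g_kz^k$ on $\Sigma$.
\end{lem}

\begin{proof}
Expanding the exponential gives
\begin{equation}\label{expand}
\bg_k=e^{\bb_q}\sum_{r\ge0}\frac1{r!}\sum\bb_{k_1}\cdots\bb_{k_r},
\end{equation}
where $1\le k_j<q$ and $k_1+\dots+k_r\in\{k-1,\,k-1+q,\dots\}$.

Let $k<q$. If $\bb_k=O(|\tau|^{-a})$ on $\Sigma$, then \eqref{harm} and Cauchy's inequality give
\begin{equation}\label{boot}
4\sin^2(\pi kp/q)\,\bb_k=\bg_k+O(|\tau|^{-a-1}).
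\end{equation}
Repeating this, we see that $\bb_k$ satisfies every bound by a negative power of $|\tau|$ that $\bg_k$ satisfies.

Suppose that $\bb_k=O(|z|^{\min(k,j)})$ for all $k<q$, as is the case for $j=0$. Then \eqref{expand} gives $\bg_k=O(|z|^{\min(k,j+1)})$, so the supposition holds with $j+1$. Hence $\bb_k=O(|z|^k)$. In \eqref{expand}, only the terms with $k_1+\dots+k_r=k-1$ now contribute to leading order. Thus \eqref{expand} and \eqref{boot} reduce to the recursion \eqref{defg}, and the lemma follows by induction on $k$.
\end{proof}

\subsection{Positivity}

\begin{proof}[Proof of Proposition \ref{stokes}]
Suppose that $c$ exists. Applying the involution $*$, we find that $\varphi^*(\tau)-\varphi(\tau-\bar c)$ is negligible. So is $\varphi(\tau)-\varphi(\tau+c-\bar c)$. Since $\varphi_n'\sim-2/(q\tau)$, the number $c$ is real. Replacing $\varphi$ by $\varphi(\cdot-c/2)$, we may assume that $c=0$.

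Put $\psi_k=-i\bb_k'$. Pair each of the functions $\bg_k,\psi_k$ with its reflection as in Lemma \ref{borel}$(iii)$. The reflections are the corresponding functions for $\varphi^*$. Hence these pairs belong to our algebra and have real transforms.

Differentiating the definition of $\bg_k$ gives $-i\bg_k'=\sum_l\bg_l\psi_{k-l}$, with indices modulo $q$. Differentiating \eqref{harm} too, and applying Lemma \ref{borel}, we obtain
\begin{equation}\label{volterra}
4\sin^2\Bigl(\frac{2\pi kp+t}{2q}\Bigr)\hat\psi_k(t)=t\,\hat\bg_k(t)=\sum_{l=1}^q(\hat\bg_l*\hat\psi_{k-l})(t)
\end{equation}
for $0<t<2\pi$. The sines do not vanish on this interval, so $\hat\psi_k$ has the sign of $\hat\bg_k$.

By Lemmas \ref{borel}$(iv)$ and \ref{asympt}, all the $\hat\bg_k$ are positive near $0$. At the first point where one of them vanished, the right side of \eqref{volterra} would be positive. Hence all the $\hat\bg_k$ and $\hat\psi_k$ are positive on $(0,2\pi)$. For $\pi<t<2\pi$ it follows that
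$$
t\,\hat\bg_k(t)\ge\int_1^2\hat\bg_1(t')\,\hat\psi_{k-1}(t-t')\,dt'\ge\mathrm{const}>0 .
$$
Now choose $k$ with $kp\equiv-1\pmod q$. The sine in \eqref{volterra} vanishes at $t=2\pi$. Thus $\hat\psi_k(t)\ge\mathrm{const}\cdot(2\pi-t)^{-2}$, contrary to Lemma \ref{borel}$(i)$.
\end{proof}

\section{Behaviour of the separatrices near the singularity and proof of Theorem \ref{th3}}\label{lower}

\subsection{Continuation of the separatrices}

Near the singularity $w=-i\pi/2$ we use coordinates $(T,v)$ defined by
$$
X=2i\log\frac{\mu T}{2i},\qquad Y=\frac{2i}T(1+v),
$$
with the principal logarithm. Then $z_+=z(T)$, and $|z_-|\le|z_+|$ when $|\mu T|\le2$. Along $P_0$ we have
\begin{equation}\label{TP0}
\mu T=2\tanh\frac{w+i\pi/2}2,\qquad v=-\frac{\mu^2T^2}4 .
\end{equation}
Let $|T|$ be large, $|\mu T|\le1$ and $|v|\le1$. With $e(T)=|T|^{-1/q}+|\mu T|^4$, formula \eqref{G} becomes
$$
T'=T+1+v+O(1/|T|),\qquad v'=v+\frac{2v+v^2+O(e(T))}T .
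$$
In particular,
\begin{equation}\label{energy}
\frac{v'}{T'^2}=\frac v{T^2}+O\Bigl(\frac{|v|^2+e(T)}{|T|^3}\Bigr).
\end{equation}
Put $m(T)=|T|^{-1/q}+|\mu T|^2$ and
$$
\mathcal D_a=\{T:\ \Im T-\Re T>a,\ |\mu T|<\delta\}.
$$
Where $|\mu T|$ is bounded below, \eqref{conv} and \eqref{TP0} define holomorphic functions $t^u,v^u$ on $\mathcal D_0$ such that the point $P^u(ht^u(T))$ has coordinates $(T,v^u(T))$.

\begin{lem}\label{cont}
There are $R,\delta>0$ such that, for small $\eps$, the functions $t^u,v^u$ extend to $\mathcal D_R$ and satisfy $v^u=O(m(T))$ there.
\end{lem}

\begin{proof}
On the part where $|\mu T|\ge\delta/4$ we have $|v^u|\le|\mu T|^2$. This part contains $\mathcal D_{\delta/\mu}$. Suppose that the functions extend to $\mathcal D_a$, $a>R$, with $|v^u|\le Mm(T)$. The constant $M$ will be fixed first, and then $R$ and $1/\delta$ will be taken large. Let $f(T)$ be the first coordinate of $G(T,v^u(T))$. Then $|f(T)-T-1|<1/4$.

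Let $T_0\in\mathcal D_{a-1/2}\cap\mathcal D_R$ with $|\mu T_0|<\delta/2$. The closed disc of centre $T_0-1$ and radius $1/4$ lies in $\mathcal D_a$. By Rouch\'e's theorem it contains exactly one $T_1$ with $f(T_1)=T_0$. Define
$$
t^u(T_0)=t^u(T_1)+1,\qquad (T_0,v^u(T_0))=G(T_1,v^u(T_1)).
$$
These formulas are holomorphic in $T_0$. They agree with the earlier definitions for $|\mu T_0|>\delta/3$, and hence wherever both apply.

Continue the backward orbit $T_1,T_2,\dots$ until $|\mu T_j|\ge\delta/2$. Each step is within $1/4$ of $-1$, and $\arg T_0\in(\pi/4,5\pi/4)$. Therefore $|T_j|\asymp|T_0|+j$. Summing \eqref{energy}, we get
\begin{align*}
\frac{|v^u(T_0)|}{|T_0|^2}&\le\mu^2+C\sum_{j\ge1}\frac{M^2m(T_j)^2+e(T_j)}{|T_j|^3}\\
&\le C'\bigl(1+M^2(R^{-1/q}+\delta^2)\bigr)\frac{m(T_0)}{|T_0|^2},
\end{align*}
with $C'\ge1$ independent of $M,R,\delta$. Take $M=2C'$ and require that $M^2(R^{-1/q}+\delta^2)\le1$. The bound is then reproduced, and the lemma follows by induction.
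\end{proof}

The function $t^u$ is injective, since $T$ can be recovered from $P^u(ht^u(T))$. Apply Koebe's distortion theorem, on discs of radius comparable to $|T|$, to the relation $t^u(f(T))=t^u(T)+1$. For a large constant $R_1$, we obtain
\begin{equation}\label{koebe}
\frac{dt^u}{dT}=1+O(m(T))\qquad\Bigl(\frac\pi3\le\arg T\le\frac{7\pi}6,\ \ R_1\le|T|\le\frac{\delta}{2\mu}\Bigr).
\end{equation}
Increasing $R_1$ and decreasing $\delta$, we make the error as small as we please.

Put $t_*=t^u(iR_1)-iR_1$. Integrate \eqref{koebe} from $iR_1$ to $ia/\mu$, where $a$ is small and fixed, and compare with \eqref{TP0}. This gives $ht_*=-i\pi/2+O(a^3)+o(1)$. Hence
\begin{equation}\label{tstar}
ht_*\to-i\pi/2 .
\end{equation}

The same arguments for $G^{-1}$ give functions $t^s,v^s$ on the reflected domain. By \eqref{JI}, the composite of $\mathcal I$ with complex conjugation sends $T$ to $-\bar T+O(1/|T|)$. By \eqref{rev} and analytic continuation, it sends the unstable graph over the sector in \eqref{koebe} into the stable graph, and
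\begin{equation}\label{revt}
t^s=-\overline{t^u}+\mathrm{const}
\end{equation}
at corresponding points.

\subsection{Proof of Theorem \ref{th3}}

The upper bound is Proposition \ref{propupper}. Suppose that the lower bound fails. Put $s_1=-\Im t_*\sim\pi/2h$. There are then $\kappa>2\pi$ and a sequence $\eps\to0$ along which
\begin{equation}\label{absurd}
\max_{[-1,1]}|\Delta|\le e^{-\kappa s_1}.
\end{equation}

\emph{First step: transport to the singularity.} Write $s=\Im\tau$, fix a large $s_0$, and consider $\Delta_*(\tau)=\Delta(h(t_*+\tau))$ on the trapezoid
$$
s_0\le s\le s_1,\qquad|\Re\tau|\le s/4 .
$$
Where $|h\tau|$ is bounded below, $\Delta_*$ is defined by \S\ref{upper} and \eqref{tstar}. Where $|h\tau|\le\delta/4$, we solve $t^u(T)=t_*+\tau$ using \eqref{koebe}, and $\Delta_*$ continues as
$$
\Delta_*=\frac{2i}T\bigl(v^u(T)-v^s(T)\bigr).
$$
There $dY^s/dX=O(1/|T|)$ by Cauchy's inequality. Thus $\Delta_*$ is holomorphic and at most $1$ in modulus on the trapezoid, and \eqref{quasi} gives
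\begin{equation}\label{quasi2}
\Delta_*(\tau+1)=\bigl(1+O(1/s)\bigr)\Delta_*(\tau).
\end{equation}

The Laplacian of $(\Re\tau/s)^2$ is at most $3/s^2$ on the trapezoid. So for every $M>0$ the function
$$
\log|\Delta_*(\tau)|+\kappa s-M(\Re\tau/s)^2-3M\log s
$$
is subharmonic. Move a point of a slanted side by an integer into $|\Re\tau|\le1$. By \eqref{quasi2} the first term changes by $O(1)$, while the third increases by at least $M/32$. If $M$ is large, the maximum is therefore attained on a horizontal side. On the upper side the function is negative by \eqref{absurd}. On the lower side it is at most $\kappa s_0$. Consequently
\begin{equation}\label{decay}
\Delta_*(\tau)=O(s^{3M}e^{-\kappa s}),
\end{equation}
uniformly in $\eps$.

\smallskip
\emph{Second step: passage to the limit.} Subtract $t_*$ from $t^u$, and normalize $t^s$ in the same way. By Montel's theorem we may assume that $v^u,v^s,t^u,t^s$ converge locally uniformly. We keep the same names for the limits. By \eqref{koebe}, $t^u$ and $t^s$ have inverses $T^u(\tau)\sim\tau$ on $\Sigma$ and $T^s(\tau)\sim\tau$ on $\Sigma^*$.

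Let $x_n(\tau)$ be the $F$-orbit of $P^u(h(t_*+\tau))$. For fixed $T$ we have $z_+=z(T)$ and $z_-\to0$. The formulas of \S\ref{coord} thus show that the limits
$$
\varphi_n(\tau)=\lim\bigl(ix_n(\tau-n/q)+\log(\eps/2)-in\alpha\bigr)
$$
exist and equal $\log z(\tau)+o(1)$ on $\Sigma$. They are $q$-periodic in $n$, because $x_{n+q}(\tau)=x_n(\tau+1)+2\pi p$. By \eqref{orbit} they satisfy \eqref{eqinner}. By \eqref{revt}, the solution obtained in the same way from the stable graph is a translate of $\varphi^*$.

\smallskip
\emph{Third step: comparison of the two times.} Let $\chi(\tau)=t^s(T^u(\tau))-\tau$, and fix $\kappa'\in(2\pi,\kappa)$. In vertical half-strips, $\chi=O(s)$. Moreover \eqref{decay} gives
$$
(v^u-v^s)(T^u(\tau))=O(e^{-\kappa's}),\qquad\chi(\tau+1)-\chi(\tau)=O(e^{-\kappa's}).
$$
Write
$$
\chi(\tau)=\oint\frac{\chi(\tau')\,d\tau'}{e^{2\pi i(\tau'-\tau)}-1}
$$
over the boundary of the rectangle $|\Re(\tau'-\tau)|\le1/2$, $s_2\le\Im\tau'\le s_3$, with $s_2$ large and fixed. The lower side contributes $O(e^{-2\pi s})$. So do the two vertical sides taken together, since $\kappa'>2\pi$. As $s_3\to\infty$, the contribution of the upper side tends to a constant independent of $\tau$.

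Thus $\chi$ is a constant plus a negligible function. After a translation of the stable parameter, the coordinates $(T,v)$ of the two limiting parametrizations differ by negligible functions. Hence $\varphi(\tau)-\varphi^*(\tau+c)$ is negligible for some $c$. This contradicts Proposition \ref{stokes}. \qed

\section{Invariant circles near the resonance}\label{circles}

In this section $(\eps,\omega)$ runs through a sequence such that $\eps>0$, $\omega>p/q$, $\eps\to0$ and $\omega\to p/q$. Thus $A\to+\infty$.

\subsection{A necessary condition}

\begin{prop}\label{necessary}
If $F$ has an invariant circle of rotation number $\omega$ for every term of the sequence, then $\limsup h^2A\le\pi^2$.
\end{prop}

\begin{proof}
We may assume that $hA\to\infty$. By Theorem \ref{th3}, it suffices to prove
\begin{equation}\label{close}
\max_{[-1,1]}|\Delta|\le e^{-(1-o(1))hA}.
\end{equation}
Let $\mathcal C\subset\R^2$ be the lift of the circle, ordered by $x$. The maps $G$ and $J$ act on it as commuting increasing homeomorphisms. The translation number of $G$ is positive, and that of $J$ is $-A$ times that of $G$. Hence
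\begin{equation}\label{order}
P<G^kP<J^{-1}P\qquad(P\in\mathcal C,\ 0<k<A).
\end{equation}

We first locate $\mathcal C$. Its orbits satisfy both $x_n-x_0=2\pi n\omega+O(1)$ and $x_n-x_0=ny_0+O(n^2\eps)$. So $y=2\pi\omega+O(\sqrt\eps)$ on $\mathcal C$, and the coordinates $(X,Y)$ apply. By \eqref{G}, the map $G^k$ increases $X$ by $kY+O(k^2h^2)$. Taking $k=\lfloor1/h\rfloor$ in \eqref{order}, we get $Y=O(h)$ on $\mathcal C$.

Consider a limit point of the curves $\mathcal C$ in scaled coordinates. By \eqref{order}, $X$ is non-decreasing and bounded along its forward pendulum trajectory. So it is an equilibrium or lies on an upper separatrix. The elliptic equilibria are isolated in this set, while $\mathcal C$ is connected and unbounded. Therefore $\mathcal C$ lies within $o(1)$ of the closed upper separatrices.

Let $w\in[-1,1]$, and choose $P\in\mathcal C$ with the same coordinate $X$ as $P^u(w)$. Fix a small $r$, and let $m=\lfloor L/h\rfloor$ with $L=L(r)$ large. The arc of $\mathcal C$ from $G^mP$ to $J^{-1}G^{-m}P$ then lies in the part $|\xi|,|\eta|<r$ of the chart $K$. By \eqref{order} it contains $G^{m+k}P$ for $0\le k<A-2m$. Lemma \ref{local} gives
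$$
|\xi(G^mP)|\le r\exp\bigl(-(1-Cr^2)h(A-2m-1)\bigr).
$$
Near $G^mP$, the derivative of $G^{-m}$ in scaled coordinates is bounded in terms of $r$. So $P$ is within $O_r(e^{-(1-Cr^2)hA})$ of the stable graph. The same argument in backward time shows that $P$ is as close to the unstable graph. Since $r$ is arbitrary, \eqref{close} follows.
\end{proof}

\subsection{A criterion for existence}

The rest of this section proves the converse.

\begin{prop}\label{sufficient}
If $\omega\to p/q$ regularly and $\limsup h^2A<\pi^2$, then $F$ has a KAM circle of rotation number $\omega$ for all but finitely many terms of the sequence.
\end{prop}

We use Moser's twist theorem in the following form \cite[\S\S32--33]{SM}. For every $N$ there is $\delta>0$ with this property. Let $\operatorname{dist}(kI_0,\Z)\ge1/(Nk^N)$ for $k\ge1$. Consider a real holomorphic map which commutes with $t\mapsto t+1$ and is $\delta$-close to $(t,I)\mapsto(t+I,I)$ on $|\Im t|<1$, $|I-I_0|<1$. Suppose that every real periodic graph meets its image. Then the map has an analytic invariant periodic graph, on which it is analytically conjugate to the translation by $I_0$.

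Put $n=\lfloor A\rfloor$ and $\mathcal R=JG^n$.

\begin{lem}\label{criterion}
Let $\omega\to p/q$ regularly. Suppose that there are numbers $\sigma\to0^+$ and real holomorphic charts $(w,\ell)$, defined on a fixed bidisc about $0$, in which
$$
G=\mathrm{id}+\sigma\bigl((1,0)+o(1)\bigr),\qquad\mathcal R(w,\ell)=(w+\ell,\ell)+o(1)
$$
uniformly on a fixed smaller bidisc. Then the conclusion of Proposition \ref{sufficient} holds.
\end{lem}

\begin{proof}
We first straighten $G$, by Lazutkin's method for difference equations (cf.\ \cite{G}). Let $f$ be bounded and holomorphic on the square $\Omega=\{|\Re w|,|\Im w|<r\}$. Take a smooth function $\chi$ of $\Re w$, equal to $0$ below $-r/2$ and to $1$ above $r/2$. Let $k$ be the Cauchy transform of $\mathbf 1_\Omega e^{w^2}f\,\bar\partial\chi$; it is $O(\sup|f|)$ on $\C$. Then $f=f_-+f_+$, where
$$
f_-=\chi f-e^{-w^2}k,\qquad f_+=(1-\chi)f+e^{-w^2}k .
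$$
These functions are holomorphic and rapidly decreasing on the half-strips $\Omega-\R_+$ and $\Omega+\R_+$ respectively. The function
$$
\mathcal Lf(w)=\sigma\sum_{j\ge1}f_-(w-j\sigma)-\sigma\sum_{j\ge0}f_+(w+j\sigma)
$$
is $O(\sup|f|)$ on $\Omega\cup(\Omega+\sigma)$, uniformly in $\sigma$. It satisfies
$$
\mathcal Lf(w+\sigma)-\mathcal Lf(w)=\sigma f(w).
$$
The operator $\mathcal L$ preserves reality and holomorphic dependence on $\ell$. Write $G=\mathrm{id}+\sigma((1,0)+V)$. For small fixed $r$, the equation $\psi=\mathcal L(V\circ(\mathrm{id}+\psi))$ has a solution $\psi=o(1)$ by contraction. After composing the chart with $\mathrm{id}+\psi$, we have exactly $G(w,\ell)=(w+\sigma,\ell)$.

Now $\mathcal R-\mathrm{id}$ is $\sigma$-periodic in $w$ and bounded on a fixed strip. On a smaller strip, its Fourier expansion gives
$$
\mathcal R(w,\ell)=\bigl(w+a(\ell),\ \ell+b(\ell)\bigr)+O(e^{-c/\sigma}),
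$$
with $c>0$, $a(\ell)=\ell+o(1)$ and $b=o(1)$. A real periodic graph and its image have fundamental arcs of equal action. The signed area between them is zero, so they meet. Applied to horizontal lines, this gives $b(\ell)=O(e^{-c/\sigma})$ for real $\ell$. By the two-constants theorem, the same holds on a smaller complex disc with a smaller $c$.

In the coordinates $t=w/\sigma$, $I=a(\ell)/\sigma$, the map $\mathcal R$ therefore tends to $(t+I,I)$ on $|\Im t|<1$, $|I|<2$. Moser's theorem with $I_0=n-A$ gives an analytic immersed arc $\gamma(t)$, $|t|<3$, such that
$$
G\gamma(t)=\gamma(t+1),\qquad\mathcal R\gamma(t)=\gamma(t+n-A)\qquad(|t|<2).
$$
Extend $\gamma$ to $\R$ by the first relation. The second persists by analyticity, so $J\gamma(t)=\gamma(t-A)$. Thus $S$ and $F$ act on $t$ as the translations by
$$
q'+qA=\frac1{q\omega-p}\qquad\text{and}\qquad p'+pA=\frac\omega{q\omega-p}.
$$
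These generate a dense subgroup of $\R$. If $\gamma$ had a double point, it would therefore be periodic, which is impossible since it is unbounded. After rescaling $t$, it parametrizes a KAM circle.
\end{proof}

To prove Proposition \ref{sufficient}, we may pass to a subsequence along which $hA$ has a limit in $[0,\infty]$. We verify the hypotheses of Lemma \ref{criterion} in two cases.

\subsection{The case $hA\to\Lambda<\infty$}

Use the coordinates $(X,AY)$ and take $\sigma=1/A$. By \eqref{G}, $(G-\mathrm{id})/\sigma$ tends to the field $(Y,-\Lambda^2\sin X)$. The map $\mathcal R$ tends to the time-one flow followed by the translation by $(-2\pi,0)$. On the upper trajectory of energy $H>\Lambda^2$, the coordinate $X$ increases by $2\pi$ in time
$$
\Pi(H)=\int_0^{2\pi}\frac{dX}{\sqrt{2(H+\Lambda^2\cos X)}} .
$$
This function decreases from $\infty$ to $0$, with negative derivative. Near the point where $X=0$ and $\Pi(H)=1$, take as coordinates the flow time $w$ from $X=0$ and $\ell=1-\Pi(H)$. The limiting field is $(1,0)$ and the limit of $\mathcal R$ is $(w+\ell,\ell)$, as required.

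\subsection{The case $hA\to\infty$}

Let $m=\lfloor L/h\rfloor$, with $L$ large and fixed. Define
\begin{align*}
U^u(w,E)&=G^mJK(e^{w-mh},\,Ee^{mh-w}),\\
U^s(w,E)&=G^{-m}K(Ee^{w+mh},\,e^{-w-mh}).
\end{align*}
These are charts on a fixed neighbourhood of $0$, and they converge in scaled coordinates. On $E=0$ they reduce to $P^u$ and $P^s$.

In the chart $K_0$, the pendulum energy measured from the separatrix has the form $\xi\eta\,k(\xi,\eta)$, with $k(0,0)\ne0$. By Lemma \ref{local}, the derivative of $\xi\eta$ along the flow is $O(\xi^2\eta^2)$. Hence $k$ is constant on the two axes. In the limits of both $U^u$ and $U^s$, the energy is therefore $k(0,0)E+O(E^2)$. It follows that, as $\eps$ and $E$ tend to $0$,
\begin{equation}\label{trans}
(U^s)^{-1}U^u(w,E)=\Bigl(w+o(1),\ (1+o(1))E+O\bigl(|\Delta(w)|/h\bigr)\Bigr).
\end{equation}

We take the chart $U^u(w,E)$ with $E=e^{\ell-nh}$ and $|w|,|\ell|<r$. Here $r$ is small and
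$$
2\pi r<\pi^2-\limsup h^2A .
$$
By Lemma \ref{local}, $G(w,\ell)=(w+h,\ell)+O(hE)$. This is the required form, with $\sigma=h$.

By Proposition \ref{propupper}, the last term of \eqref{trans} is $o(E)$. So $G^m$ sends the point $(w,\ell)$ to the point of the chart $K$ where
$$
\xi=e^{w+\ell-(n-m)h+o(1)},\qquad\eta=e^{-w-mh+o(1)} .
$$
Since $nh\,e^{-nh}\to0$, Lemma \ref{local} shows that the next $n-2m$ iterates stay in this chart and are linear up to factors $1+o(1)$. They end at a point where $\xi=e^{w+\ell-mh+o(1)}$ and $\xi\eta=(1+o(1))E$. Applying $G^mJ$, we obtain $\mathcal R(w,\ell)=(w+\ell,\ell)+o(1)$. This completes the proof of Proposition \ref{sufficient}. \qed

\section{Proof of Theorem \ref{th1}}\label{proof1}

The symmetry $(x,y)\mapsto(-x,-y)$ commutes with $F$ and changes the sign of rotation numbers. Replacing $(\omega,p/q)$ by $(-\omega,-p/q)$ leaves $\rho$ unchanged and changes $A$ into $-A$ modulo $1$. We may thus assume that $\omega>p/q$. As $\eps\to0$ and $\omega\to p/q$, formula \eqref{defA} gives
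$$
h^2A\sim\frac{\rho\,\eps^q}{q^2(\omega-p/q)} .
$$
Let $\eps_*^q=\pi^2q^2(\omega-p/q)/\rho$, and fix $0<\delta<1$.

By Proposition \ref{necessary}, if $\omega$ is close enough to $p/q$, there is no invariant circle of rotation number $\omega$ for $\eps=(1+\delta)\eps_*$. This proves $(i)$.

If $(ii)$ failed, then for some $\delta$ there would be a regular sequence $\omega\to p/q$, and parameters $0<\eps\le(1-\delta)\eps_*$, without a KAM circle. This contradicts Proposition \ref{sufficient}.

Finally, Proposition \ref{necessary} gives the lower bound for $\omega^+(\eps)-p/q$ in $(iii)$. For the upper bound, choose $\omega=\omega(\eps)$ so that $A\equiv\sqrt2\pmod1$ and $h^2A\to\pi^2-\delta$, and apply Proposition \ref{sufficient}. \qed

\section{Proof of Theorem \ref{th2}}\label{proof2}

For rational $r$, define $B(r)$ by stopping the sum \eqref{brjuno} before the first vanishing $r^{(k)}$. Let $r=p/q=[a_0;a_1,\dots,a_m]$, with $q\ge2$ and $a_m\ge2$, lie in the given interval. Let $\omega_n$ be as in \eqref{noble}, and put $r_n=[a_0;a_1,\dots,a_m,n]$.

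We cut the series \eqref{brjuno} at the index $m$, as in \cite[\S7]{BM}. For $\omega=\omega_n$ or $\omega=r_n$, the sum of the first $m$ terms tends to $B(r)$. The remainder is
$$
\omega^{(0)}\cdots\omega^{(m-1)}B(\omega^{(m)})=\bigl(1/q+O(1/n)\bigr)\bigl(\log n+o(1)\bigr).
$$
Hence
\begin{equation}\label{Bn}
B(\omega_n)=B(r)+\frac{\log n}q+o(1),\qquad B(r_n)=B(r)+\frac{\log n}q+o(1).
\end{equation}
Since $q^2|\omega_n-r|\sim1/n$, Theorem \ref{th1} gives
$$
\log\eps_c(\omega_n)+\beta B(\omega_n)=\frac{\beta-1}q\log n+\beta B(r)+\frac1q\log\frac{\pi^2}{\rho(r)}+o(1).
$$
This is unbounded if $\beta\ne1$. If $\beta=1$, it tends to
$$
c(r)=B(r)+\frac1q\log\frac{\pi^2}{\rho(r)} .
$$
The same is true with $r_n$ in place of $r$. It therefore suffices to show that $c(r_n)\to-\infty$.

Let $q_n\sim nq$ be the denominator of $r_n$, and let $g_k,b_k$ now denote the numbers \eqref{defg} attached to $r_n$. As in \cite{D}, we keep a single term of the positive recursion. Since $b_k\ge g_k/4$, we have
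$$
g_{k+1}\ge g_k/4,\qquad g_{k+q+1}\ge b_kb_q/2\ge g_kb_q/8,
$$
whenever the indices are at most $q_n$. Moreover $|qr_n-p|=1/q_n$, so
$$
b_q=\frac{g_q}{4\sin^2(\pi/q_n)}\ge\frac{q_n^2}{4^q\pi^2}.
$$
It follows that $g_{q_n}\ge4^{-q}(b_q/8)^{\lfloor(q_n-1)/(q+1)\rfloor}$, and so
$$
\frac1{q_n}\log\rho(r_n)\ge\frac2{q+1}\log n-O(1).
$$
With \eqref{Bn}, this yields
$$
c(r_n)\le\Bigl(\frac1q-\frac2{q+1}\Bigr)\log n+O(1).
$$
The right side tends to $-\infty$, because $q\ge2$. \qed

\section{Questions}\label{questions}

For $\beta=1$, the counterexamples of \S\ref{proof2} have two consecutive large partial quotients. The second enters $-\log\eps_c$ with the weight it has in $B$, and the first with a larger weight. It would be interesting to find an arithmetic function which approximates $-\log\eps_c$ with bounded error. Our method does not provide one, since its estimates are not uniform in $p/q$.

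One may also ask for the power of $h$ and the constant hidden in Theorem \ref{th3}, which are known for $q=1$ \cite{G}. They should give the second term in Theorem \ref{th1}$(ii)$.

\end{document}
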